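\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[margin=1.10in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{The recovery of smoothness from stability and the necessity of the Lipschitz condition in rough differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a converse to Lyons' theorem for each individual elliptic equation: if its flows are uniformly Lipschitz on a ball of the $p$-variation rough path metric, then its vector fields are $\CC^{p}$ after a change of coordinates. The largest roughness that the equation tolerates therefore equals its smoothness in the best coordinates. For Euler schemes, whose driving signals take values in the Butcher group, the same holds in the given coordinates.
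\end{abstract}

\section{Overview}

For bounded Lipschitz vector fields $f=(f_1,\dots,f_d)$ on $\R^n$ and a path $x$ of finite length in $\R^d$, the equation
\begin{equation*}
dy_t=f(y_t)\,dx_t,\qquad y_0=\xi ,
\end{equation*}
has a unique solution. Write $\Phi_x(\xi)$ for its terminal value. Gronwall's inequality bounds the Lipschitz constant $\|D\Phi_x\|_\infty$ in terms of the length of $x$. Using the integral of Young \cite{young}, Lyons \cite{lyons94} replaced the length by the $p$-variation for $p<2$. He then reached every $p\ge1$ \cite{lyons98} by lifting $x$ to the step-$[p]$ nilpotent Lie group and measuring the $p$-variation $\|x\|_p$ of the lift. The price is smoothness of $f$, in the $\Lip(\gamma)$ scale of Stein \cite{stein}. The following part of his theorem is contained in \cite[Theorem 10.26]{fv} and its corollaries.

\begin{theorem}[Lyons]\label{lyons}
Suppose $f$ is $\Lip(\gamma)$ with $\gamma>p\ge1$. On each set $\{\|x\|_p\le R\}$ the constants $\|D\Phi_x\|_\infty$ are bounded, and $x\mapsto\Phi_x$ is uniformly continuous from the $p$-variation metric to the uniform metric.
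\end{theorem}

Later proofs keep a hypothesis of the same kind \cite{gub04,davie,gub10,bailleul}. In the approach of Lyons and Yang \cite{ly} it is used twice. First, $p-1$ derivatives allow a one-form to be read as a slowly varying closed one-form on the group, and this defines the integral. Then one more derivative is spent in dividing $f(y)-f(y')$ by $y-y'$, and this makes the Picard iterations converge.

Davie \cite{davie} constructed equations for which uniqueness fails when $1<\gamma<p<3$, and others for which existence fails at $\gamma=p-1$. Such examples show that the theorem cannot be improved for all equations at once. They do not say whether a \emph{given} equation must be smooth in order to be driven by rough signals. The literal answer is no. A smooth equation written in non-smooth coordinates satisfies the conclusion of Theorem \ref{lyons} for every $p$, and so does any equation with $d=1$ \cite{sussmann}. We show that, when the vector fields span the space, a bad choice of coordinates is the only exception.

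\subparagraph{Stable equations}

We ask for as little as possible of the conclusion of Theorem \ref{lyons}.

\begin{definition}\label{basic}
Let $f$ be $\Lip(1)$, that is, bounded and Lipschitz.
\begin{itemize}
\item $f$ is \emph{$p$-stable} if there are $\delta,C>0$ such that $\|D\Phi_x\|_\infty\le C$ for all piecewise linear $x$ with $\|x\|_p\le\delta$.
\item $f$ is \emph{elliptic} if $|f(y)^{T}\zeta|\ge c|\zeta|$ for some $c>0$ and all $y,\zeta\in\R^n$.
\item A \emph{change of coordinates} is a diffeomorphism $u$ of $\R^n$ such that $u-\id$ and $u^{-1}-\id$ are $\Lip(2)$. We write $u_*f=(Du\,f)\circ u^{-1}$.
\end{itemize}
\end{definition}

Only ordinary differential equations occur in this definition, so it makes sense before anything is known about the smoothness of $f$. Changes of coordinates form a group. They conjugate the flows, and they preserve the class $\Lip(1)$, ellipticity and $p$-stability. Below, $\CC^p$ is the H\"older--Zygmund space, which equals $\Lip(p)$ when $p$ is not an integer.

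\begin{theorem}\label{headline}
Suppose $f$ is $\Lip(1)$ and elliptic. If $f$ is $p$-stable for some $p>1$, then $u_*f\in\CC^p$ for some change of coordinates $u$. Consequently
\begin{equation*}
\sup\{p\ge1: f\text{ is $p$-stable}\}=\sup\{\gamma\ge1: u_*f\text{ is }\Lip(\gamma)\text{ for some }u\}.
\end{equation*}
\end{theorem}

The hypothesis concerns first derivatives only, while the conclusion produces $p$ of them. Theorem \ref{main} below adds two complements. Continuity in the driving signal alone forces $p-1$ derivatives, and no more. Under H\"ormander's condition of step $\nu$, stability forces $p/\nu$ derivatives.

\subparagraph{Integrable one-forms}

The linear case shows where the change of coordinates comes from. A closed one-form can be integrated along any path, however irregular the form may be. Apart from this freedom, the one-forms treated in \cite{lyons98,ly} are essentially the only integrable ones.

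\begin{theorem}\label{forms}
Let $p>1$ and let $\alpha$ be a bounded continuous one-form on $\R^d$. Suppose the integrals of $\alpha$ along piecewise linear paths with $\|x\|_p\le1$, from arbitrary starting points, are uniformly bounded. Then $\alpha$ is the sum of a closed one-form and a one-form in $\CC^{p-1}$.
\end{theorem}

Conversely, by \cite{lyons98}, the bound holds if $\alpha$ is the sum of a closed form and a $\Lip(p-1+\varepsilon)$ form. In the Young range there is related work on the duality between H\"older forms and fractional currents \cite{bouafia}. In Theorem \ref{headline} the change of coordinates takes the place of the closed form.

\subparagraph{Euler schemes and the Butcher group}

Replace the flow along each segment $h$ of $x$ by the Euler step $y\mapsto y+f(y)h$, or by the inverse of such a step. The driving signal then lifts to the Butcher group \cite{butcher,gub10}. Stability estimates for forward schemes under a $\Lip(\gamma)$ hypothesis are due to Davie \cite{davie} and Friz and Zhang \cite{fz}, and they were applied to residual networks by Bayer, Friz and Tapia \cite{bft}. An Euler step depends on the affine structure of $\R^n$, and here the converse needs no change of coordinates. For elliptic $f$ we obtain
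\begin{equation*}
f\in\Lip(\gamma)\text{ with }\gamma>p\quad\Longrightarrow\quad\text{the Euler scheme is $p$-stable}\quad\Longrightarrow\quad f\in\CC^p .
\end{equation*}

\subparagraph{Loops and invariant metrics}

A loop of size $r$ with trivial truncated signature can be traversed about $r^{-p}$ times within a bounded budget of $p$-variation. Stability therefore produces a Riemannian metric which the flow around such a loop distorts by only $O(r^p)$. A map close to the identity which is almost an isometry cannot oscillate much at the scale $r$. The oscillation of this particular map records the Lie brackets of $f$ at frequency $1/r$, so the brackets are smoother than expected. In harmonic coordinates the vector fields inherit the gain, and the argument can be repeated.

Several of these ingredients are known. Defining an invariant norm by a supremum over products goes back to Rota and Strang \cite{rs}, and invariant structures for groups of non-smooth maps are familiar from quasiconformal geometry \cite{tukia}. We pass from norms to inner products by the Binet--Legendre construction of Matveev and Troyanov \cite{mt}. That smooth brackets give smooth vector fields in suitable coordinates is a theorem of Stovall, Street and Yao \cite{ss,sy}, in the tradition of DeTurck and Kazdan \cite{dk}. Lemma \ref{harmonic} is a global version of it, proved here in the form we need. The new step is the passage from a bound on the flows to the smoothness of the brackets.

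\subparagraph{Conclusion}

For an elliptic equation, both uses of the Lipschitz condition are forced. Continuity in the driving signal requires the $p-1$ derivatives that define the integral, and Lipschitz dependence on the initial point requires the further derivative spent in the division. Up to the endpoint and the choice of coordinates, no different proof of Theorem \ref{lyons} can cover more elliptic equations.

\section{Definitions and Properties}

Throughout, $f$ is $\Lip(1)$, $p>1$, and $N\ge p+1$ is a fixed integer. The letter $r$ denotes a sufficiently small negative power of $2$. Constants $C,c>0$ do not depend on $r$, on the driving signal or on the point of $\R^n$. We write $[p]$ for the integer part of $p$, and $\lfloor\gamma\rfloor$ for the largest integer strictly below $\gamma$. A function $\varphi$ is $\Lip(\gamma)$ if its derivatives of order at most $\lfloor\gamma\rfloor$ are bounded and those of order $\lfloor\gamma\rfloor$ are $(\gamma-\lfloor\gamma\rfloor)$-H\"older. Its Taylor polynomial $P$ of degree $\lfloor\gamma\rfloor$ at $y$ then satisfies $|\varphi(z)-P(z)|\le C|z-y|^\gamma$.

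Fix $\kappa>0$ with $2\kappa\max_i\|f_i\|_\infty\le1$. A \emph{kernel} is a Schwartz function $K$ whose Fourier transform is supported in the annulus $\{\kappa/2\le|\zeta|\le2\kappa\}$, and $K_r(y):=r^{-n}K(y/r)$. Convolution with $K_r$ annihilates polynomials. An estimate involving $K$ is understood to hold for every kernel, uniformly over sets of kernels that are bounded in Schwartz space. For $t>0$, a bounded function $\varphi$ belongs to $\CC^t$ if and only if
\begin{equation*}
\|K_r*\varphi\|_\infty\le Cr^t .
\end{equation*}
We have $\Lip(t)\subseteq\CC^t$, with equality for non-integer $t$. For these and other standard properties of $\CC^t$ see \cite{triebel}.

We treat flows and Euler schemes together. A \emph{letter} is a vector $h\in\R^d$ or its formal inverse $\bar h$, and has length $|h|$. A \emph{word} $w$ is a finite sequence of letters. We write $|w|$ for the sum of their lengths, $\bar w$ for the inverse word, and $[w,w']=ww'\bar w\bar w'$.

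\begin{definition}[The Two Schemes]
In the \emph{flow scheme}, $\Phi_h$ is the time-one flow of $f(\cdot)h$, and $S(h)=\exp(h)$ in the step-$[p]$ free nilpotent group over $\R^d$. In the \emph{Euler scheme}, only letters with $|h|\,\|Df\|_\infty\le\frac12$ are admitted, $\Phi_h(y)=y+f(y)h$, and $S(h)$ is the element of the Butcher group of order $[p]$ which equals $h^i$ on the single vertex labelled $i$ and vanishes on all other trees. In both schemes
\begin{equation*}
\Phi_{\bar h}=\Phi_h^{-1},\quad S(\bar h)=S(h)^{-1},\quad \Phi_{ww'}=\Phi_{w'}\circ\Phi_w,\quad S(ww')=S(w)S(w').
\end{equation*}
\end{definition}

Both groups lie in a graded algebra truncated at degree $[p]$. Let $\pi_l$ be the projection to degree $l$, and put $|g|=\sum_{l=1}^{[p]}\|\pi_lg\|^{1/l}$. Expanding the product gives
\begin{equation}\label{length}
\|\pi_lS(w)\|\le C|w|^l .
\end{equation}
A word with $M$ letters defines a path $x$ on $[0,M]$, starting at $0$, with increments $h$ for the letter $h$ and $-h$ for $\bar h$. In the flow scheme $x$ is piecewise linear, and the signature $S_{s,t}(w)$ of its restriction to $[s,t]$ is defined for all real $s\le t$. In the Euler scheme we use integer times only. Taking suprema over partitions, we set
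\begin{equation*}
\|w\|_p^p=\sup\sum_k|S_{t_k,t_{k+1}}(w)|^p,\qquad
d_p(w,w')=\max_{l\le[p]}\,\sup\Big(\sum_k\big\|\pi_l\big(S_{t_k,t_{k+1}}(w)-S_{t_k,t_{k+1}}(w')\big)\big\|^{p/l}\Big)^{l/p},
\end{equation*}
the latter for words with the same number of letters.

\begin{definition}[Stability and Continuity]
A scheme is \emph{$p$-stable} if $\|D\Phi_w\|_\infty$ is bounded on $\{\|w\|_p\le\delta\}$ for some $\delta>0$. It is \emph{$p$-continuous} if there is $\delta>0$ such that, for every $\varepsilon>0$, there is $\varepsilon'>0$ with $\|\Phi_w-\Phi_{w'}\|_\infty\le\varepsilon$ whenever $\|w\|_p,\|w'\|_p\le\delta$ and $d_p(w,w')\le\varepsilon'$.
\end{definition}

When these terms are applied to $f$ itself they refer to the flow scheme, in agreement with Definition \ref{basic}.

\begin{definition}[Test Words]
For $i,j,k\in\{1,\dots,d\}$, let $\ell^1=[re_i,re_j]$ in the flow scheme and $\ell^1=(re_i)(re_j)\overline{(re_i+re_j)}$ in the Euler scheme. Put $\ell^{m+1}=[re_k,\ell^m]$. We call $\ell=\ell^N$ a \emph{test word of size $r$}, and write $V_\ell=\Phi_\ell-\id$.
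\end{definition}

The element $S(\ell^1)-1$ has no terms of degree less than $2$, and each commutator raises this degree by one. Hence $S(\ell)=1$. Also $|\ell|\le Cr$, and the number of letters of $\ell$ depends only on $N$.

A word is \emph{assembled} if it is given as a concatenation of single letters, test words and inverses of test words. Its \emph{cost} $c_p(w)=\lambda+\eta$ is the sum of the total length $\lambda$ of the single letters and the sum $\eta$ of the $p$th powers of the sizes of the test words. A scheme is \emph{weakly $p$-stable} if there are $c_0>0$ and $C_0\ge1$ such that $\|D\Phi_w\|_\infty\le C_0$ for all assembled words with $c_p(w)\le c_0$.

\begin{lemma}\label{cost}
Let $w$ be assembled with $\lambda,\eta\le1$, and let $w^\circ$ be obtained from $w$ by replacing every letter of every test word by $0$. Then
\begin{equation*}
\|w\|_p^p\le C(\lambda^p+\eta),\qquad\|w^\circ\|_p\le C\lambda,\qquad d_p(w,w^\circ)\le C\eta^{1/p}.
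\end{equation*}
In particular, a $p$-stable scheme is weakly $p$-stable.
\end{lemma}

\begin{proof}
Complete test words have signature $1$. So $S_{s,t}(w)=g\,S_{s,t}(w^\circ)\,g'$, where $g$ and $g'$ are the signatures of the incomplete portions of test words at the two ends of $[s,t]$. Let $e$ be the total length of these portions, and $\mu$ the length of $w^\circ$ on $[s,t]$. By (\ref{length}),
\begin{equation*}
|S_{s,t}(w)|\le C(e+\mu),\qquad|S_{s,t}(w^\circ)|\le C\mu,\qquad\|\pi_l(S_{s,t}(w)-S_{s,t}(w^\circ))\|\le Ce(e+\mu)^{l-1}.
\end{equation*}
Over any partition, $\sum\mu^p\le\lambda^p$ and $\sum e^p\le C\eta$, since the portions cut from one test word are disjoint. This gives the first two bounds. The third follows from H\"older's inequality,
$\sum(e(e+\mu)^{l-1})^{p/l}\le(\sum e^p)^{1/l}(\sum(e+\mu)^p)^{1-1/l}$.
\end{proof}

We now compare $V_\ell$ with a linear operator applied to $f$. In the flow scheme, $\int\varphi_t\,dx_t$ is the Stieltjes integral. In the Euler scheme it denotes the sum over the letters of $\varphi$ applied to the increment of $x$, with $\varphi$ evaluated before the step for a letter $h$ and after the step for a letter $\bar h$. With this convention the trajectory of $y$ satisfies $y_t=y+\int_0^tf(y_s)\,dx_s$ in both schemes.

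For an $n\times d$ matrix $A$ with columns $A_i$, and a continuous function $\varphi=(\varphi_1,\dots,\varphi_d)$ on $\R^n$, define
\begin{equation*}
L^A_w\varphi(y)=\int\varphi(y+Ax_t)\,dx_t,\qquad\Omega^A_{ij}\varphi=\partial_{A_i}\varphi_j-\partial_{A_j}\varphi_i,\qquad\tau_a\varphi=\varphi(\cdot+a).
\end{equation*}
If the path of $w$ is closed, then $L^A_{[h,w]}=(\tau_{Ah}-1)L^A_w$. Computing $L^A_{\ell^1}$ directly, we find, in the sense of distributions,
\begin{align}
L^A_\ell\varphi&=(\tau_{rA_k}-1)^{N-1}\int_0^r\!\!\int_0^r\tau_{aA_i+bA_j}\Omega^A_{ij}\varphi\,da\,db&&\text{in the flow scheme},\label{Lflow}\\
L^A_\ell\varphi&=r(\tau_{rA_k}-1)^{N-1}(\tau_{rA_i}-1)\varphi_j&&\text{in the Euler scheme}.\label{Leuler}
\end{align}
In both cases $L^A_\ell$ annihilates polynomials of degree less than $N$.

\begin{lemma}[Linearization]\label{linear}
Suppose $f$ is $\Lip(s)$ with $1\le s\le N-1$, and $\ell$ is a test word of size $r$. Then $\|V_\ell\|_\infty\le Cr^{s+1}$, $\|DV_\ell\|_\infty\le Cr^s$, and
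\begin{equation}\label{lin}
\big|V_\ell(y)-L_\ell^{f(y_0)}f(y)\big|\le C\big(r^{s+2}+r^{s+1}|y-y_0|\big),\qquad\forall y,y_0\in\R^n .
\end{equation}
\end{lemma}

\begin{proof}
Fix $y$. Let $P$ be the Taylor polynomial of $f$ at $y$, multiplied by a smooth cutoff equal to $1$ on the unit ball about $y$, and let $R=f-P$. On a ball of radius $Cr$ about $y$ we have $|R|\le Cr^s$ and $|DR|\le Cr^{s-1}$. Let $y_t$ and $z_t$ be the trajectories of $y$ along $\ell$ for $f$ and for $P$, and let $T$ be the final time.

The maps associated with $P$ depend smoothly on $r$. The map of $\ell^1$ is $\id+O(r^2)$ together with all its spatial derivatives, and each commutator gains a factor $r$. So the map of $\ell$ is $\id+O(r^{N+1})$, together with its derivative. From
\begin{equation*}
y_t-z_t=\int_0^t\big(P(y_v)-P(z_v)\big)\,dx_v+\int_0^tR(y_v)\,dx_v
\end{equation*}
we get $\sup|y_t-z_t|\le Cr\sup|y_t-z_t|+Cr^{s+1}$. Thus $\sup|y_t-z_t|\le Cr^{s+1}$, which gives the bound on $V_\ell$. The first integral above is now $O(r^{s+2})$, and $z_T=y+O(r^{N+1})$ with $N+1\ge s+2$. Since $y_t=y+f(y)x_t+O(r^2)$, we obtain
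\begin{equation*}
V_\ell(y)=\int_0^TR(y_t)\,dx_t+O(r^{s+2})=L^{f(y)}_\ell R(y)+O(r^{s+2}).
\end{equation*}
Replacing $f(y)$ by $A=f(y_0)$ changes the last expression by at most $Cr^{s+1}|y-y_0|$. As $L^A_\ell P(y)=0$, this proves (\ref{lin}).

For $s=1$ the bound on $DV_\ell$ holds because each letter moves the derivative by $O(r)$. For $s>1$ the Jacobians satisfy $J_t=I+\int_0^tDf(y_v)J_v\,dx_v$, and the same equation with $DP(z_v)$ in place of $Df(y_v)$. Since $|Df(y_v)-DP(z_v)|\le Cr^{s-1}$, the two Jacobians differ by $O(r^s)$. The Jacobian for $P$ is $I+O(r^{N+1})$ at time $T$.
\end{proof}

\begin{lemma}[Deconvolution]\label{deconv}
Let $\varphi$ be bounded and continuous, and let $A$ satisfy $2\kappa|A_i|\le1$ for all $i$ and $|A^T\zeta|\ge c|\zeta|$. Suppose $|K_r*L^A_\ell\varphi(y_0)|\le Cr^{\sigma+1}$ for all test words of size $r$. Then, uniformly in $A$ and $y_0$,
\begin{equation*}
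|K_r*\Omega^A_{ij}\varphi(y_0)|\le Cr^{\sigma-1}\ \text{ in the flow scheme},\qquad|K_r*\varphi_j(y_0)|\le Cr^{\sigma}\ \text{ in the Euler scheme}.
\end{equation*}
\end{lemma}

\begin{proof}
By (\ref{Lflow}), $L^A_\ell\varphi$ is obtained from $r^2\Omega^A_{ij}\varphi$ by the Fourier multiplier $\mu_k(r\zeta)$, where
\begin{equation*}
\mu_k(\zeta)=(e^{\mathrm{i}\zeta\cdot A_k}-1)^{N-1}\,b(\zeta\cdot A_i)\,b(\zeta\cdot A_j),\qquad b(t)=\int_0^1e^{\mathrm{i}t\theta}\,d\theta .
\end{equation*}
By (\ref{Leuler}) with $i=k$, in the Euler scheme it is obtained in the same way from $r\varphi_j$, with $\mu_k(\zeta)=(e^{\mathrm{i}\zeta\cdot A_k}-1)^N$. On the annulus, $|\zeta\cdot A_k|\le1$ for all $k$ and $\max_k|\zeta\cdot A_k|\ge c$. Hence $\sum_k|\mu_k|^2\ge c$ there. Given $K$, define kernels $K^k$ by $\widehat{K^k}=\widehat K\,\overline{\mu_k}/\sum_m|\mu_m|^2$. They stay in a bounded set as $A$ varies, and $\widehat K=\sum_k\widehat{K^k}\mu_k$. Apply the hypothesis to $K^k$ and the $k$th test word, and sum over $k$.
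\end{proof}

\begin{lemma}[Freezing of Coefficients]\label{freeze}
If $a$ is $\Lip(s)$ with $s\ge1$ and $v$ is $\Lip(t)$ with $t>0$, then
\begin{equation*}
\big|K_r*(a\,\partial_kv)(y)-a(y)\,K_r*\partial_kv(y)\big|\le Cr^{\min(s,t)}.
\end{equation*}
Here $a\,\partial_kv$ means $\partial_k(av)-v\,\partial_ka$ if $v$ is not differentiable.
\end{lemma}

\begin{proof}
We may assume $t\le s$. With $P,Q$ the Taylor polynomials of $a,v$ at $y$, write
\begin{equation*}
(a-a(y))\,\partial_kv=(a-a(y))\,\partial_k(v-Q)+(a-P)\,\partial_kQ+(P-a(y))\,\partial_kQ ,
\end{equation*}
and integrate against $K_r(y-z)\,dz$. The third term is a polynomial and contributes nothing. The second is bounded by $C|z-y|^s(1+|z-y|)^t$ and contributes $O(r^s)$. After an integration by parts, the first contributes at most
$C\int(|\nabla K_r(z)||z|+|K_r(z)|)|z|^t\,dz\le Cr^t$.
\end{proof}

The next lemma is the global form of the result of Street and Yao \cite{sy}. The coordinates are defined by a resolvent equation, as in Zvonkin's transformation \cite{zvonkin}.

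\begin{lemma}[Harmonic Coordinates]\label{harmonic}
Suppose $f$ is elliptic and $\Lip(s)$, $1\le s<\sigma<s+1$, and all the brackets $[f_i,f_j]=Df_j\,f_i-Df_i\,f_j$ belong to $\CC^{\sigma-1}$. Then $u_*f\in\CC^\sigma$ for some change of coordinates $u$.
\end{lemma}

\begin{proof}
The operator $\mathcal L=\sum_i(f_i\cdot\nabla)^2$ has the uniformly elliptic Lipschitz principal coefficient $ff^T$ and the bounded drift $b=\sum_iDf_i\,f_i$. For $\lambda\ge1$ we solve $\lambda v-\mathcal Lv=b$ as follows. Solve the Dirichlet problem with zero data on large balls in $W^{2,2n}$. The maximum principle gives $|v|\le C/\lambda$. The interior $W^{2,2n}$ estimate, rescaled to balls of radius $\lambda^{-1/2}$, gives $|Dv|\le C\lambda^{-1/2}$ and a uniform $\frac12$-H\"older bound on $Dv$ (see \cite[Theorems 9.15, 9.1 and 9.11]{gt}). Letting the balls exhaust $\R^n$, we obtain a solution $v\in W^{2,2n}_{loc}\cap\Lip(3/2)$. Fix $\lambda$ so large that $\|Dv\|_\infty\le\frac12$.

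Then $u=\id+v$ is a diffeomorphism and $\mathcal Lu=\lambda v$. The functions $F_j=Du\,f_j$ lie in $\Lip(1/2)\cap W^{1,2n}_{loc}$ and satisfy
\begin{equation}\label{divcurl}
\sum_if_i\cdot\nabla F_i=\lambda v,\qquad f_i\cdot\nabla F_j-f_j\cdot\nabla F_i=Du\,[f_i,f_j],\qquad Du=Ff^T(ff^T)^{-1}.
\end{equation}
Suppose $F$ is $\Lip(t)$ for some $t>0$, and put $\theta=\min(t,\sigma-1)$. By the third equation $Du$ is $\Lip(\min(t,s))$, so the right sides of the first two equations lie in $\CC^\theta$. Fix $y_0$ and let $A=f(y_0)$. By Lemma \ref{freeze}, the convolutions with $K_r$ of $\sum_i\partial_{A_i}F_i$ and of $\Omega^A_{ij}F$ are $O(r^\theta)$ at $y_0$. Now
\begin{equation*}
\sum_i\partial_{A_i}^2F_j=\sum_i\partial_{A_i}\Omega^A_{ij}F+\partial_{A_j}\sum_i\partial_{A_i}F_i ,
\end{equation*}
and the operator on the left has symbol $-|A^T\zeta|^2$. Dividing by this symbol on the annulus gives $|K_r*F_j(y_0)|\le Cr^{1+\theta}$. Hence $F\in\CC^{\min(t+1,\sigma)}$.

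Starting from $t=\frac12$ and passing through the half-integers, we reach $F\in\CC^\sigma$. By (\ref{divcurl}) $Du$ is then $\Lip(s)$, so $u-\id$ and $u^{-1}-\id$ are $\Lip(s+1)$. Since $\sigma<s+1$, composition with $u^{-1}$ preserves $\CC^\sigma$, and $u_*f=F\circ u^{-1}\in\CC^\sigma$.
\end{proof}

We end this section with the analogue of Theorem \ref{lyons} for the Euler scheme. It is not used in proving the converse, and the argument is that of Davie \cite{davie}.

\begin{lemma}\label{sufficient}
If $f$ is $\Lip(\gamma)$ with $\gamma>p$, then its Euler scheme is $p$-stable.
\end{lemma}

\begin{proof}
We may assume $\gamma<[p]+1$. Write $\|E\|=\max(\|E\|_\infty,\|DE\|_\infty)$. For $g$ in the Butcher group let $B_g$ be its B-series truncated at order $[p]$. The term of a tree with $l$ vertices is $O(|g|^l)$ times an elementary differential of class $\Lip(\gamma+1-l)$. If $|g|$, $|g'|$ and the length of the letter $a$ are at most a small number $\rho$, then
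\begin{equation}\label{bseries}
\|B_{g'}\circ B_g-B_{gg'}\|+\|\Phi_a-B_{S(a)}\|\le C\rho^\gamma .
\end{equation}
Indeed, for smooth $f$ the left side is $O(\rho^{[p]+1})$ by Butcher's composition theorem \cite{butcher}. Replacing $f$ by its Taylor polynomial at $y$ changes the values and first derivatives of all these maps by $O(\rho^\gamma)$ within distance $C\rho$ of $y$.

Suppose further that $\Phi=B_g+E$ and $\Phi'=B_{g'}+E'$ with $\|E\|\le\rho$. The terms of order less than $[p]$ in $DB_{g'}$ are $C\rho$-Lipschitz. The terms of order $[p]$ vary by at most $C\rho^{[p]}\|E\|^{\gamma-[p]}\le C\rho^\gamma$ between $B_g(y)$ and $\Phi(y)$. With (\ref{bseries}) this gives
\begin{equation}\label{compose}
\|\Phi'\circ\Phi-B_{gg'}\|\le(1+C\rho)(\|E\|+\|E'\|)+C\rho^\gamma .
\end{equation}
We claim that $\|\Phi_w-B_{S(w)}\|\le M\rho^\gamma$ whenever $\rho:=\|w\|_p\le\delta$, and argue by induction on the number of letters. If $\rho>0$, let $w'$ be the longest initial subword with $\|w'\|_p^p\le\rho^p/2$, and write $w=w'aw''$. By superadditivity $\|w''\|_p^p\le\rho^p/2$. Two applications of (\ref{compose}) give
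\begin{equation*}
\|\Phi_w-B_{S(w)}\|\le(1+C\delta)\,2^{1-\gamma/p}M\rho^\gamma+C\rho^\gamma ,
\end{equation*}
provided $\delta$ is small in terms of $M$, so that the intermediate errors are at most $\rho$. Since $2^{1-\gamma/p}<1$, the induction closes for $M$ large and $\delta$ small. The claim bounds $\|D\Phi_w\|_\infty$.
\end{proof}

\section{Stability, Continuity and Regularity of the Vector Fields}

The mechanism is easiest to see for $n=1$, $f_1=1$ and $f_2=\varphi$. The derivative of the flow is then $\exp\int\varphi'(y_t)\,dx^2_t$. Stability says that this integral is bounded on a ball of $p$-variation, so one expects $\varphi'$ to have $p-1$ derivatives. That is the content of Theorem \ref{forms}, which we prove first.

\medskip
\begin{proof}[Proof of Theorem \ref{forms}]
We use the flow scheme with $n=d$ and $A=I$. By Lemma \ref{cost}, a test word of size $r$ may be repeated at least $cr^{-p}$ times while keeping $\|x\|_p\le1$. The integral is additive, so $\|L^I_\ell\alpha\|_\infty\le Cr^p$. By Lemma \ref{deconv}, $\|K_r*\Omega^I_{ij}\alpha\|_\infty\le Cr^{p-2}$.

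Take a Littlewood--Paley decomposition $\alpha=\alpha^0+\sum_rK_r*\alpha$, where $\alpha^0$ is smooth with bounded derivatives, and put
\begin{equation*}
\beta^r_j=\Delta^{-1}\sum_i\partial_iK_r*\Omega^I_{ij}\alpha=K_r*\alpha_j-\partial_j\Delta^{-1}K_r*\operatorname{div}\alpha .
\end{equation*}
The first expression gives $\|\beta^r\|_\infty\le Cr^{p-1}$, so $\beta=\alpha^0+\sum_r\beta^r$ belongs to $\CC^{p-1}$. The second shows that $\alpha-\beta$ is closed.
\end{proof}

For an equation in higher dimensions there are two difficulties. The Jacobians do not commute, and a matrix with bounded powers need not be near the identity, because it may be a rotation. Also, at the outset $Df$ is only measurable. The following two lemmas deal with these points. The first turns boundedness into approximate isometry, and the second shows that the rotations cannot oscillate.

\begin{lemma}[Invariant Metric]\label{metric}
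Suppose $f$ is elliptic and the scheme is weakly $p$-stable. Then there is a Lipschitz map $G$ from $\R^n$ to the symmetric matrices, with $cI\le G\le CI$, such that for every test word $\ell$ of size $r$,
\begin{equation}\label{isometry}
\big|D\Phi_\ell^T\,(G\circ\Phi_\ell)\,D\Phi_\ell-G\big|\le Cr^p\quad\text{almost everywhere}.
\end{equation}
\end{lemma}

\begin{proof}
Call a \emph{piece} a letter $te_i$ with $t$ small and rational, a test word of small size, or the inverse of one of these. We take them so small that each has cost at most $c_0/2$. Let $\Gamma$ be the countable set of words assembled from pieces, including the empty word. Any $w\in\Gamma$ splits into at most $1+2c_p(w)/c_0$ blocks of cost at most $c_0$. So for some constant $\Lambda$,
\begin{equation*}
\|D\Phi_w\|_\infty\le C_0e^{\Lambda c_p(w)},\qquad\forall w\in\Gamma .
\end{equation*}
The maps $\Phi_w$, $w\in\Gamma$, form a countable group of bi-Lipschitz maps. By Rademacher's theorem there is an invariant set $E$ of full measure on which all of them are differentiable. For $y\in E$ define the norm
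\begin{equation*}
\|v\|_y=\sup_{w\in\Gamma}e^{-\Lambda c_p(w)}|D\Phi_w(y)v| .
\end{equation*}
Then $|v|\le\|v\|_y\le C_0|v|$. For a piece $a$, the chain rule applied to $a$ and to $\bar a$ gives
\begin{equation}\label{norms}
e^{-\Lambda c_p(a)}\|v\|_y\le\|D\Phi_a(y)v\|_{\Phi_a(y)}\le e^{\Lambda c_p(a)}\|v\|_y .
\end{equation}

For a symmetric convex body $B$ put $Q(B)=|B|^{-1}\int_Bvv^T\,dv$. Then $Q(TB)=TQ(B)T^T$ for invertible $T$. If $e^{-\theta}B'\subseteq B\subseteq e^{\theta}B'$, comparing integrals and volumes shows that $Q(B)$ lies between $e^{-(2n+2)\theta}Q(B')$ and $e^{(2n+2)\theta}Q(B')$. Define $G(y)=Q(B_y)^{-1}$, where $B_y$ is the unit ball of $\|\cdot\|_y$. Then $G$ is measurable, $cI\le G\le CI$, and (\ref{norms}) gives
\begin{equation}\label{pieces}
\big|D\Phi_a^T\,(G\circ\Phi_a)\,D\Phi_a-G\big|\le Cc_p(a)\quad\text{on }E .
\end{equation}
This contains (\ref{isometry}).

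It remains to show that $G$ agrees almost everywhere with a Lipschitz function; such a modification does not affect (\ref{isometry}). Take $a=te_i$. Then $D\Phi_a=I+O(|t|)$, so (\ref{pieces}) gives $|G\circ\Phi_a-G|\le C|t|$ almost everywhere. Let $\psi\in C^1_c$. Changing variables, with a Jacobian determinant $1+O(|t|)$, we get
\begin{equation*}
\Big|\int G\,(\psi\circ\Phi_a^{-1}-\psi)\Big|\le C|t|\,\|\psi\|_{L^1}.
\end{equation*}
Letting $t\to0$ yields $|\int G\,f_i\cdot\nabla\psi|\le C\|\psi\|_{L^1}$. By mollification this holds for all compactly supported Lipschitz $\psi$. By ellipticity $e_k=\sum_ib_{ki}f_i$ with $b_{ki}\in\Lip(1)$, and so
\begin{equation*}
\partial_k\psi=\sum_if_i\cdot\nabla(b_{ki}\psi)-\psi\sum_if_i\cdot\nabla b_{ki}.
\end{equation*}
Therefore $|\int G\,\partial_k\psi|\le C\|\psi\|_{L^1}$, which means that $G\in W^{1,\infty}$.
\end{proof}

\begin{lemma}[Rigidity]\label{korn}
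Suppose $f$ is elliptic and $\Lip(s)$ with $1\le s\le N-1$, and the scheme is weakly $p$-stable. Then for every test word $\ell$ of size $r$,
\begin{equation*}
\|K_r*V_\ell\|_\infty\le Cr^{\sigma+1},\qquad\sigma=\min(p,s+1).
\end{equation*}
\end{lemma}

\begin{proof}
Write $V=V_\ell$ and expand (\ref{isometry}) with $D\Phi_\ell=I+DV$. Since $G$ is Lipschitz, Lemma \ref{linear} gives
\begin{equation*}
|G\,DV+DV^TG|\le C\big(r^p+\|V\|_\infty+\|DV\|_\infty^2\big)\le Cr^\sigma\quad\text{almost everywhere}.
\end{equation*}
Fix $y_0$. Put $W=G(y_0)V$ and $e_{kl}=\partial_kW_l+\partial_lW_k$. Using again that $G$ is Lipschitz and $|DV|\le Cr^s$,
\begin{equation*}
|e_{kl}(y)|\le C\big(r^\sigma+r^s|y-y_0|\big).
\end{equation*}
We now use the identity behind Korn's inequality, $\Delta W_k=\sum_l(\partial_le_{kl}-\frac12\partial_ke_{ll})$. With the kernels $K^l=\partial_l\Delta^{-1}K$ it reads
\begin{equation*}
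K_r*W_k=r\sum_l\big(K^l_r*e_{kl}-\tfrac12K^k_r*e_{ll}\big).
\end{equation*}
Hence $|K_r*W(y_0)|\le Cr(r^\sigma+r^{s+1})\le Cr^{\sigma+1}$. Multiply by $G(y_0)^{-1}$.
\end{proof}

The metric $G$ is never shown to be better than Lipschitz, however large $p$ is. This suffices because $\Phi_\ell$ moves points by only $O(r^{s+1})$.

Continuity in the driving signal is exploited differently. After each loop we steer the solution back to its starting point. If the loop displaced it too much, the steering letters would add up to a visible driving signal with no visible effect.

\begin{lemma}[Steering]\label{steer}
Suppose $f$ is elliptic and the scheme is $p$-continuous. Then $\|V_\ell\|_\infty\le Cr^p$ for every test word $\ell$ of size $r$.
\end{lemma}

\begin{proof}
Fix $y$, and let $y'=\Phi_\ell(y)$ and $\rho=|y'-y|$. Then $\rho\le Cr$, and we may assume $\rho>0$. Put $A=f(y)$ and $A^+=A^T(AA^T)^{-1}$. For $|z|\le2\rho$ we have $\Phi_{A^+z}(y')=y'+z+E(z)$, where $E$ is continuous and $|E|\le C\rho^2\le\rho/2$. By Brouwer's theorem there is $z$ with $z+E(z)=y-y'$, and $\rho/2\le|z|\le2\rho$. The letter $h=A^+z$ satisfies $c\rho\le|h|\le C\rho$ and $\Phi_{\ell h}(y)=y$.

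Fix a small constant $\lambda_0>0$, and choose an integer $M$ with $\lambda_0/2\le M|h|\le\lambda_0$. The assembled word $w=(\ell h)^M$ fixes $y$. The word $w^\circ$ of Lemma \ref{cost} acts as $h^M$, so
\begin{equation*}
\Phi_{w^\circ}(y)=y+Mz+O(\lambda_0^2),\qquad M|z|\ge c\lambda_0 .
\end{equation*}
If $\lambda_0$ is small enough, it follows that $|\Phi_w(y)-\Phi_{w^\circ}(y)|\ge2\varepsilon$, for some $\varepsilon>0$ independent of $y$ and $\ell$. For this word $\eta=Mr^p$. By Lemma \ref{cost}, if $\lambda_0$ is small and $\eta$ is below a suitable constant $\eta_0>0$, then $\|w\|_p,\|w^\circ\|_p\le\delta$ and $d_p(w,w^\circ)\le\varepsilon'$. This would contradict $p$-continuity. Hence $\eta_0\le Mr^p\le Cr^p/\rho$.
\end{proof}

To go beyond elliptic equations we add the brackets to the system. For an integer $\nu\ge2$, let $\mathfrak g$ be the span of the Lie monomials of degree at most $\nu$ in the tensor algebra over $\R^d$, with a fixed basis of such monomials. If $f$ is $\Lip(\nu)$, the corresponding brackets form a $\Lip(1)$ system $\tilde f$ whose letters are the elements of $\mathfrak g$. The approximation of brackets by oscillating controls used below is classical; see \cite{liu}.

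\begin{lemma}\label{extend}
Suppose $f$ is $\Lip(\nu)$ and $p$-stable with $p>\nu$. Then the flow scheme of $\tilde f$ is weakly $q$-stable for $q=p/\nu$.
\end{lemma}

\begin{proof}
Let $h\in\mathfrak g$ with $|h|\le1$. By Chow's theorem and dilation \cite[Chapter 7]{fv}, there is a piecewise linear path $x_h$ in $\R^d$ whose step-$[p]$ signature is $\exp(h)$ and whose length is at most $C|h|^{1/\nu}$. Taylor expansion to order $\nu$ in terms of the signature gives
\begin{equation*}
\Phi_{x_h}(y)=y+\tilde f(y)h+O(|h|^{1+1/\nu}).
\end{equation*}
Let $w$ be an assembled word for $\tilde f$ of small cost $c_q(w)$, and identify $\bar h$ with $-h$. Replace each letter $h$ of $w$ by $M$ copies of $x_{h/M}$, and call the resulting path $x^M$. Each copy differs from the flow of $\tilde fh/M$ by $O(M^{-1-1/\nu})$. As $\tilde f$ is Lipschitz, $\Phi_{x^M}$ converges uniformly to the map $\tilde\Phi_w$ of the system $\tilde f$.

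We estimate $\|x^M\|_p$ as in Lemma \ref{cost}. The signature of $x^M$ over an interval is $g\,g_*\,g'$, where $g,g'$ come from incomplete copies of the paths $x_{h/M}$ and $g_*$ is a product of factors $\exp(h/M)$. Complete test words can be deleted from $g_*$, being commutators of depth greater than $[p]$. Let $\mu$ be the sum of $|h|/M$ over the remaining factors; then $\mu\le1$, because $c_q(w)$ is small. A term of degree $l$ in their product involves at least $l/\nu$ elements of $\mathfrak g$, so $|g_*|\le C\mu^{1/\nu}$. Summing $p$th powers over a partition,
\begin{equation*}
\|x^M\|_p^p\le C\,c_q(w)+CM^{1-q}\sum|h|^q ,
\end{equation*}
where the sum is over all letters of $w$. Since $q>1$, we have $\|x^M\|_p\le\delta$ when $c_q(w)$ is small and $M$ is large. The bound on $\|D\Phi_{x^M}\|_\infty$ passes to the uniform limit $\tilde\Phi_w$.
\end{proof}

\begin{theorem}[Regularity from Stability and from Continuity]\label{main}
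Let $f$ be $\Lip(1)$ and $p>1$.
\begin{enumerate}
\item[(i)] If $f$ is elliptic and $p$-stable, then $u_*f\in\CC^p$ for some change of coordinates $u$.
\item[(ii)] If $f$ is elliptic and $p$-continuous, and $p>2$, then $u_*f\in\CC^{p-1}$ for some change of coordinates $u$.
\item[(iii)] If $f$ is elliptic and its Euler scheme is $p$-stable, then $f\in\CC^p$. If instead the Euler scheme is $p$-continuous and $p>2$, then $f\in\CC^{p-1}$.
\item[(iv)] Suppose $f$ is $\Lip(\nu)$ and its brackets of length at most $\nu$ form an elliptic system $\tilde f$. If $f$ is $p$-stable and $p>\nu$, then $u_*\tilde f\in\CC^{p/\nu}$ for some change of coordinates $u$.
\end{enumerate}
\end{theorem}

Before the proof we comment on the hypotheses and the exponents.

\begin{enumerate}
\item The exponent $p$ in (i) and (iii) cannot be raised. In (i), take $f_1=\partial_1$, $f_2=\partial_2+\varphi(y_1)\partial_3$ and $f_3=\partial_3$ on $\R^3$, where $\varphi$ is $\Lip(\gamma)$ with $\gamma>1$ and is not $\Lip(\gamma')$ for any $\gamma'>\gamma$. Then $[f_1,f_2]=\varphi'(y_1)f_3$. If $u_*f$ were $\Lip(\gamma')$, the coefficient in this relation would be $\Lip(\gamma'-1)$ along the integral curves of $u_*f_1$, and $\varphi$ would be $\Lip(\gamma')$. So no change of coordinates improves $f$. Yet both schemes are $p$-stable when $\gamma>p$, by Theorem \ref{lyons} and Lemma \ref{sufficient}.

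\item The same example shows that $p-1$ is optimal in (ii). Its solution involves only the integral $\int\varphi(\xi_1+x^1)\,dx^2$, so it is $p$-continuous as soon as $\gamma>p-1$, by the continuity of the rough integral \cite[Section 10.6]{fv}. Thus $p$-continuity does not imply $p$-stability.

\item The change of coordinates in (i) is needed. If $u$ is a change of coordinates which is not $C^2$, the fields $u_*\partial_i$ are $p$-stable for every $p$ but are not all $C^1$. By (iii), their Euler scheme is $p$-stable for no $p>1$.

\item Some spanning condition is needed. For $n=d=1$, the field $\min(|y|,1)$ is $p$-stable for every $p$. Its two one-sided derivatives at the zero are $\pm1$ in all coordinates.

\item By (iv) and Theorem \ref{lyons}, a system as in (iv) is $p$-stable for every $p$ if and only if, for every $\gamma$, it is $\Lip(\gamma)$ in some coordinates. We do not claim that the exponent $p/\nu$ is optimal.

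\item We do not decide whether $f\in\CC^p$ implies $p$-stability. For weak stability there is no gap when $p$ is not an integer. The proof of (i) uses only weak $p$-stability. Conversely, if $u_*f$ is $\Lip(p)$, Lemma \ref{linear} with $s=p$ shows that in the new coordinates each letter or test word $a$ has $\|D\Phi_a\|_\infty\le1+Cc_p(a)$, so $f$ is weakly $p$-stable.
\end{enumerate}

\begin{proof}
Put $q=p$ if the scheme is assumed to be stable, and $q=p-1$ if it is assumed to be continuous. We prove (i), (ii) and (iii) together, and in the first case we use only weak $p$-stability, which holds by Lemma \ref{cost}.

Suppose $f$ is $\Lip(s)$ with $1\le s<q$, and let $\sigma$ satisfy $s<\sigma<s+1$ and $\sigma\le q$. Note that $s\le N-1$. By Lemma \ref{korn} in the first case and Lemma \ref{steer} in the second,
\begin{equation*}
\|K_r*V_\ell\|_\infty\le Cr^{\sigma+1}
\end{equation*}
for all test words of size $r$. Fix $y_0$ and let $A=f(y_0)$. Integrating (\ref{lin}) against $K_r(y_0-y)\,dy$ gives
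\begin{equation*}
|K_r*L^A_\ell f(y_0)|\le C(r^{\sigma+1}+r^{s+2})\le Cr^{\sigma+1},
\end{equation*}
uniformly in $y_0$. So Lemma \ref{deconv} applies.

In the Euler scheme it gives $|K_r*f_j(y_0)|\le Cr^\sigma$, that is, $f\in\CC^\sigma$. In the flow scheme it gives $|K_r*\Omega^A_{ij}f(y_0)|\le Cr^{\sigma-1}$, and by Lemma \ref{freeze},
\begin{equation*}
\big|K_r*[f_i,f_j](y_0)-K_r*\Omega^A_{ij}f(y_0)\big|\le Cr^s\le Cr^{\sigma-1}.
\end{equation*}
Hence $[f_i,f_j]\in\CC^{\sigma-1}$, and Lemma \ref{harmonic} provides a change of coordinates with $u_*f\in\CC^\sigma$. The flows of $u_*f$ are $u\circ\Phi_w\circ u^{-1}$. As $u$ is bi-Lipschitz, $u_*f$ is again elliptic and is again weakly $p$-stable, or $p$-continuous.

Start from $s=1$ and repeat this step with $\sigma=\min(q,s+1/\sqrt2)$. The intermediate exponents are not integers, so at each of them $\CC^\sigma=\Lip(\sigma)$. After finitely many steps $\sigma=q$. In the flow scheme we take for $u$ the composition of the finitely many changes of coordinates. This proves (i), (ii) and (iii).

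For (iv), Lemma \ref{extend} shows that the elliptic system $\tilde f$ is weakly $(p/\nu)$-stable, and $N\ge p/\nu+1$. The argument above applies to $\tilde f$ with $p/\nu$ in place of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{headline}]
The first assertion is Theorem \ref{main}(i). Since $\CC^p\subseteq\Lip(\gamma)$ for $\gamma<p$, it shows that the left supremum is at most the right one. If $u_*f$ is $\Lip(\gamma)$, then $u_*f$, and hence $f$, is $p$-stable for all $1\le p<\gamma$ by Theorem \ref{lyons}. Every $\Lip(1)$ system is $1$-stable by Gronwall's inequality. This gives the opposite inequality.
\end{proof}

\end{document}
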